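\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\mathsf e}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cv}{\rightsquigarrow}

\begin{document}

\title{The scaling limits of time-changed random walks,\\ and Liouville Brownian motion at and beyond criticality}
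\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all scaling limits of diffusive random walks on $\R^d$ with arbitrary speed measures, assuming only that the clocks are tight. Each limit is a Brownian motion time-changed by the inverse of a subordinator whose Laplace exponent is a position-dependent complete Bernstein function. For $d\ge2$, every such process is a limit of simple random walks with site-dependent holding times. We then find the limit for the mean holding times $e^{\gamma h}$, where $h$ is the planar massive discrete Gaussian free field, for every $\gamma>0$. It is Liouville Brownian motion for $\gamma<2$ and critical Liouville Brownian motion for $\gamma=2$. For $\gamma>2$ it is critical Liouville Brownian motion time-changed by the inverse of an independent $(2/\gamma)$-stable subordinator.
\end{abstract}

\tableofcontents

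\section{Introduction and Main Results}

A speed measure prescribes how long a Markov process lingers in each part of space. Let $W$ be standard Brownian motion in $\R^d$, let $\nu$ be a smooth measure, and let $A^\nu$ be its positive continuous additive functional (PCAF); see \cite{CF,FOT}. Composing $W$ with the inverse of $A^\nu$ gives Brownian motion time-changed by $\nu$. A prominent example is Liouville Brownian motion \cite{Be15,GRV,RV}. The discrete counterpart is a random walk whose mean holding time depends on its position.

In dimension one, the scaling limit of such walks is determined by the vague limit of their speed measures. This is a theorem of Stone \cite{St}, extended to resistance forms by Croydon, Hambly and Kumagai \cite{CHK}. It relies on points having positive capacity, and it fails for $d\ge2$. In these dimensions, Chen and Yu \cite{CY} recently proved convergence to Brownian motion time-changed by $\nu$ when the speed measures are suitable mollifications of a fixed smooth Radon measure $\nu$ with full quasi-support. Independent heavy-tailed holding times lead instead to the non-Markovian fractional kinetics process, as shown by Ben Arous and \v Cern\'y \cite{BC}.

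We answer two questions. Which processes can be limits when the speed measures are arbitrary? And which of them is the limit in the lattice model of Liouville Brownian motion, where the speed measure is the exponential of a discrete free field?

\medskip

For $N\ge1$, let $W^N$ be a conservative pure jump Markov process on $\R^d$ with bounded jump rate, symmetric with respect to Lebesgue measure. Write $P^N_t$ and $P_t$ for the transition kernels of $W^N$ and $W$. We always assume the following.

\begin{enumerate}[label=(W.\arabic*)]
\item\label{W1} If $x_N\to x$, then $W^N$ started at $x_N$ converges in law to $W$ started at $x$ in the Skorokhod space $\DD([0,\infty);\R^d)$.
\item\label{W2} For all $t>0$ and $x\in\R^d$, $P^N_t(x,\cdot)\to P_t(x,\cdot)$ in total variation.
\end{enumerate}

The walks of \cite{CY} satisfy these conditions, by Donsker's theorem and the central limit theorem in total variation. So does \emph{simple random walk} on $\LL_N:=N^{-1}\Z^d$ with jump rate $dN^2$, under the following convention. We identify a site $x$ with the cell $x+[0,1/N)^d$, and after each jump we place the walk uniformly in its new cell. A measure on $\LL_N$ is likewise spread uniformly over cells.

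A \emph{speed measure} is $\mu_N=\rho_N\,dx$ with $\rho_N\ge0$ locally bounded. The clock and the time-changed walk are
\[
A^N_t:=\int_0^t\rho_N(W^N_r)\,dr,\qquad X^N_t:=W^N_{\inf\{r:A^N_r>t\}}\quad (t<A^N_\infty).
\]
For a probability density $p$, let $\P_p$ denote the law with initial distribution $p\,dx$. Our only condition on the speed measures is:

\begin{enumerate}
\item[(T)] For every density $p$ and every $t>0$, the sequence $(A^N_t)_N$ is tight under $\P_p$.
\end{enumerate}

When $\rho_N>0$, this says that the exit times of $X^N$ from each ball are tight. It holds if $\sup_N\mu_N(D)<\infty$ for every ball $D$, but it also allows these masses to diverge.

We next describe the limits. For a measure $\Pi$ on $\R^d\times[0,\infty)$ and $\la>0$, put
\begin{equation}\label{e:nu}
\nu_\la^\Pi(dx):=\int_{u\in[0,\infty)}\frac{\la}{1+\la u}\,\Pi(dx,du).
\end{equation}
We call $\Pi$ a \emph{depth measure} if $\nu^\Pi_1$ is smooth. We then drop the superscript when there is no ambiguity. All the $\nu_\la$ are smooth, since
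\begin{equation}\label{e:comp}
(\la\wedge1)\nu_1\le\nu_\la\le(\la\vee1)\nu_1.
\end{equation}
Let $S=S^\Pi$ be the nondecreasing right continuous process that starts at $0$ and, given $W$, has independent increments with
\begin{equation}\label{e:S}
\E\big[e^{-\la(S_t-S_r)}\mid W\big]=\exp\big(-(A^{\nu_\la}_t-A^{\nu_\la}_r)\big).
\end{equation}
To construct it, write $\Pi(dx,du)=\nu_1(dx)\pi(x,du)$. Give $S$ the drift $\pi(W_t,\{0\})\,dA^{\nu_1}_t$. Let traps of depth $u>0$ arrive with Poisson intensity $u^{-1}\pi(W_t,du)\,dA^{\nu_1}_t$, and at each of them let $S$ jump by an independent exponential variable of mean $u$. Set
\[
X^\Pi_t:=W_{\inf\{r:S_r>t\}}.
\]
If $\Pi=\nu\otimes\delta_0$, this is Brownian motion time-changed by $\nu$. If $\Pi=dx\otimes u^{-\alpha}du$ with $0<\alpha<1$, it is the fractional kinetics process.

We write $\mu_N\cv\Pi$ if, for every density $p$ and all $t_1,\dots,t_k\ge0$,
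\[
(W^N,A^N_{t_1},\dots,A^N_{t_k})\longrightarrow(W,S^\Pi_{t_1},\dots,S^\Pi_{t_k})\quad\text{in law under }\P_p.
\]

\begin{thm}[Classification of the limits]\label{T1}
\begin{enumerate}[label=\rm(\roman*)]
\item Condition {\rm(T)} holds if and only if every subsequence has a further subsequence along which $\mu_N\cv\Pi$ for some depth measure $\Pi$. The limit $\Pi$ of a convergent sequence is unique.
\item Suppose that $\mu_N\cv\Pi$ and that $S^\Pi$ is unbounded $\P_p$-a.s. Then the processes under $\P_p$ can be coupled so that, almost surely, $X^N_t\to X^\Pi_t$ for all but countably many $t$. If $S^\Pi$ is also strictly increasing, the convergence is locally uniform.
\end{enumerate}
\end{thm}

\begin{thm}[Every limit occurs]\label{T2}
Let $d\ge2$ and let $W^N$ be simple random walk. For every depth measure $\Pi$ there are measures $\mu_N$ on $\LL_N$, charging every site, such that $\mu_N\cv\Pi$.
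\end{thm}

We turn to the second question. Let $d=2$ and fix $m>0$. Let $G^N_\beta$ and $G_\beta$ be the $\beta$-resolvent densities of simple random walk and of $W$; see Subsection \ref{S:green}. Let $h=h^N$ be the centered Gaussian field on $\LL_N$ with covariance $\pi G^N_m$. This is the massive discrete Gaussian free field, and
\[
n:=\operatorname{Var}h(x)=\log N+O(1).
\]
Given $h$ and $\gamma>0$, let $\mathsf X^N$ be the walk on $\LL_N$ that starts at the origin, waits at $x$ for an exponential time of mean $e^{\gamma h(x)}$, and then jumps to a uniformly chosen neighbor.

For $0<\gamma\le2$, let $M_\gamma$ be the Liouville measure of the continuum field with covariance $\pi G_m$; see Subsection \ref{S:gmc}. Let $\mathcal B^\gamma$ be Brownian motion from the origin time-changed by $M_\gamma$. Thus $\mathcal B^2$ is the critical Liouville Brownian motion of Rhodes and Vargas \cite{RV}.

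\begin{thm}[The walk in the free field, for every $\gamma$]\label{T3}
For every $\gamma>0$ there are deterministic numbers $a_N$ such that the conditional law of $(\mathsf X^N_{a_Nt})_{t\ge0}$ given $h$ converges in distribution, as a random probability measure on $\DD([0,\infty);\R^2)$, to the conditional law given $M_{\gamma\wedge2}$ of the following process.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\gamma<2$, the limit is $\mathcal B^\gamma$, and $a_N=2N^2e^{\gamma^2n/2}\asymp N^{2+\gamma^2/2}$.
\item If $\gamma=2$, the limit is $\mathcal B^2$, and $a_N=2N^2e^{2n}n^{-1/2}\asymp N^4(\log N)^{-1/2}$.
\item If $\gamma>2$, the limit is $\mathcal B^2\circ\sigma^{-1}$, and
\[
a_N\asymp N^{2\gamma}(\log N)^{1-5\gamma/4}.
\]
Here $\sigma$ is a subordinator with Laplace exponent $\la^{2/\gamma}$, independent of $(M_2,\mathcal B^2)$.
\end{enumerate}
\end{thm}

\begin{remark}\rm
\begin{enumerate}[label=(\roman*)]
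\item The closest classification results concern i.i.d.\ trapping landscapes. They are due to Ben Arous, Cabezas, \v Cern\'y and Royfman \cite{BCCR} for $d=1$, where spatially subordinated Brownian motions were introduced, and to \v Cern\'y and Wassmer \cite{CW} for $d\ge2$. Those papers allow non-exponential holding times. Theorem \ref{T1} assumes no independence, stationarity or scaling relation.

\item For a single $\la$, the compactness behind Theorem \ref{T1} is a random walk version of that of Dal Maso and Mosco \cite{DM}; see also \cite{BDM}. Limits with a single positive depth are analogous to the two-temperature models of homogenization theory \cite{DGR}.

\item Ooi \cite{O} proved annealed convergence to $\mathcal B^\gamma$ in the $L^2$ regime $\gamma<\sqrt2$. For the walk on a torus in a zero boundary field at low temperature, which corresponds to $\gamma>2$, Cortines, Gold and Louidor \cite{CGL} obtained a spatial K-process on the longer equilibrium time scale. Cortines, Louidor, Ma and Svejda \cite{CLMS} recently proved aging for that model. We use neither result and claim no priority for aging. Parts (ii) and (iii) of Theorem \ref{T3} identify the whole trajectory on the time scale needed to travel a macroscopic distance; to our knowledge these limits are new.

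\item In Theorem \ref{T3}(iii), $a_N$ is defined through the Gaussian expectation \eqref{e:kappa}. We determine its order, but we do not prove that $a_N/(N^{2\gamma}(\log N)^{1-5\gamma/4})$ converges.
\end{enumerate}
\end{remark}

The proofs rest on three ideas.
\begin{enumerate}[label=(\roman*)]
\item We do not work in the varying spaces $L^2(\mu_N)$ to obtain compactness. We take limits of the Feynman--Kac semigroups of $\la A^N$ on $L^2(dx)$, for all $\la$ at once. The spectral theorem for the Green operator of $\mu_N$ then forces the form \eqref{e:nu}, with $u$ as the spectral variable.
\item On the lattice, this Green operator is nearly block diagonal whenever an energy condition holds. The measure $\Pi$ is then the limit of the empirical measure of block depths. No further analysis of trajectories is needed.
\item For $\gamma>2$, a ball contains of order $\log N$ relevant traps, and they lie of order $\log\log N$ below the maximum of $h$. This is outside the bounded window described by the extremal process \cite{BL}. We prove a law of large numbers for these traps by comparing them directly with the critical measure. The unknown shape of a trap enters through a single constant.
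\end{enumerate}
The barrier and truncated second moment arguments in (iii) are adapted from \cite{AS,DRSV,Be17}, and the splitting into a coarse and a fine field is in the spirit of \cite{BDZ}.

Section \ref{S2} collects the background. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}, respectively.

Constants $c,C>0$ may vary between occurrences and never depend on $N$. We write $a_N\asymp a_N'$ if $c\le a_N/a_N'\le C$. The inner products of $L^2=L^2(dx)$ and $L^2(\mu)$ are $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle_\mu$, and $\mu(f)=\int f\,d\mu$. We use $\bP,\bE$ for the law of a random environment. Estimates are asserted for large $N$.

\section{Preliminaries}\label{S2}

\subsection{Smooth measures and Feynman--Kac semigroups}

Let $\sE(f,g)=\frac12\int\nabla f\cdot\nabla g\,dx$ on $H^1=H^1(\R^d)$. We take quasi-continuous versions of functions in $H^1$. The following facts can be found in \cite[Chapters 2, 5 and 6]{FOT} and \cite[Chapters 4 and 5]{CF}.

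A measure charging no polar set is smooth if it is Radon, or if it integrates a quasi-continuous function that is positive quasi-everywhere. Every smooth measure is the increasing limit of its restrictions to a sequence of compact sets on which it has finite energy. For smooth $\nu$ we have $\int\E_xA^\nu_t\,dx=t\nu(\R^d)$. The semigroup
\[
T^\nu_tf(x):=\E_x\big[e^{-A^\nu_t}f(W_t)\big]
\]
has Dirichlet form $\sE(f,g)+\nu(fg)$ on $H^1\cap L^2(\nu)$. If $\nu$ is Radon, $C_c^\infty$ is a core for this form.

Put $T^{N,\la}_tf(x):=\E_x[e^{-\la A^N_t}f(W^N_t)]$. The resolvents of $P^N$, $P$, $T^{N,\la}$ and $T^\nu$ are denoted by $R^N_\beta$, $R_\beta$, $R^{N,\la}_\beta$ and $R^\nu_\beta$.

\begin{lemma}\label{L:FK}
Let $\Pi$ be a depth measure. If $T^{N,\la}_t\to T^{\nu_\la}_t$ strongly in $L^2$ for all $t>0$ and all rational $\la>0$, then $\mu_N\cv\Pi$. Moreover, the laws of $(W,S^\Pi)$ under the measures $\P_p$ determine $\Pi$.
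\end{lemma}

\begin{proof}
We may assume that $p$ is bounded. For $0=t_0<\dots<t_k$ and $f_i\in C_c(\R^d)$, the Markov property gives
\[
\E_p\prod_{i=1}^kf_i(W^N_{t_i})e^{-\la_i(A^N_{t_i}-A^N_{t_{i-1}})}
=\big\langle p,\,T^{N,\la_1}_{t_1}f_1\,T^{N,\la_2}_{t_2-t_1}f_2\cdots T^{N,\la_k}_{t_k-t_{k-1}}f_k\big\rangle .
\]
By \eqref{e:S}, this converges for rational $\la_i>0$ to the same expectation for $(W,S)$. Regard the clock increments as elements of $[0,\infty]$, so that they are tight jointly with $W^N$. Any limit law agrees with that of $(W,S)$ on the event that all increments are finite. This event therefore has probability one, which proves convergence.

By \eqref{e:S}, the laws of $(W,S)$ determine each $\nu_\la$. Uniqueness for the Stieltjes transform shows that these measures determine $\Pi$.
\end{proof}

To check $\mu_N\cv\Pi$ it suffices to use one strictly positive density $p_0$ and rational times. Indeed, $p/p_0$ can be approximated in $L^1(p_0\,dx)$ by bounded continuous functions, the clocks are monotone, and $S$ is continuous in probability. Thus $\cv$ is a convergence of laws in a metric space, and subsequence and diagonal arguments apply to it.

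Write $\Pi^k\to\Pi$ for the corresponding convergence of $(W,S^{\Pi^k})$ to $(W,S^\Pi)$. It holds in each of the following cases:
\begin{equation}\label{e:cases}
\nu^{\Pi^k}_\la\uparrow\nu^\Pi_\la\ \text{ for all }\la,\qquad\text{or}\qquad
|\nu^{\Pi^k}_\la-\nu^\Pi_\la|(D)\to0\ \text{ for all $\la$ and all balls }D.
\end{equation}
Indeed, in both cases the PCAFs in \eqref{e:S} converge in $\P_p$-probability.

\begin{lemma}\label{L:approx}
Let $\mu^k_N\le\mu_N$ have clocks $A^{N,k}$. Suppose that $\mu^k_N\cv\Pi^k$ for each $k$, that $\Pi^k\to\Pi$, and that
\[
\lim_{k\to\infty}\limsup_{N\to\infty}\E_p\big[1\wedge(A^N_t-A^{N,k}_t)\big]=0
\]
for all $t$ and all bounded $p$. Then $\mu_N\cv\Pi$.
\end{lemma}

\begin{proof}
Test against a bounded Lipschitz function, and let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Lattice Green functions}\label{S:green}

For simple random walk and $x,z\in\LL_N$, set
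\[
G^N_\beta(x,z):=N^d\int_0^\infty e^{-\beta t}\,\P_x(W^N_t\text{ is in the cell of }z)\,dt,\qquad g_N:=G^N_1(0,0).
\]
We use these standard consequences of the local central limit theorem \cite{LL}. For fixed $\beta>0$, $G^N_\beta\to G_\beta$ locally uniformly off the diagonal. For $d\ge2$ we have $G^N_\beta(0,0)\sim g_N\to\infty$, and on bounded sets
\begin{equation}\label{e:G}
\begin{aligned}
G^N_\beta(x,z)&=\frac1\pi\log\frac1{|x-z|+1/N}+O(1)&&(d=2),\\
G^N_\beta(x,z)&\le C(|x-z|+1/N)^{2-d}&&(d\ge3).
\end{aligned}
\end{equation}

\subsection{Gaussian multiplicative chaos}\label{S:gmc}

We need three groups of published results. A centered Gaussian field $\psi$ is called H\"older regular if $\bE(\psi(x)-\psi(z))^2\le C|x-z|^c$, where the constants may depend on the field.

\begin{enumerate}[label=(M.\arabic*)]
\item\label{M1} Let $h^\e$ be a smooth convolution approximation at scale $\e$ of the field with covariance $\pi G_m$. For $\gamma<2$, the measures $e^{\gamma h^\e-\frac{\gamma^2}2\bE(h^\e)^2}dx$ converge in probability to a limit $M_\gamma$. For $\gamma=2$ they converge after multiplication by $\sqrt{\log(1/\e)}$, and this defines $M_2$. The limits are non-atomic and have full support \cite{Be17,DRSV,JSW}. They are smooth measures whose PCAFs are strictly increasing and unbounded \cite{GRV,RV}.

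\item\label{M2} (Junnila and Saksman \cite[Theorem 1.1 and Lemma 3.2]{JS}.) Let $\psi_N,\tilde\psi_N$ be H\"older regular fields on a closed ball whose covariances differ by a uniformly bounded amount. Let $c_N>0$ be arbitrary, and consider $c_Ne^{\psi_N-\bE\psi_N^2/2}dx$ and $c_Ne^{\tilde\psi_N-\bE\tilde\psi_N^2/2}dx$. If the second sequence is tight, so is the first. Suppose in addition that the difference of the covariances tends to zero uniformly away from the diagonal, and that the second sequence converges in law to a non-atomic random measure. Then the first has the same limit in law.

\item\label{M3} (Madaule, Rhodes and Vargas \cite{MRV}.) There are H\"older regular fields $\tilde h_t$ on $\R^2$, with variance $t$ and covariance $-\log(|x-z|+e^{-t})+O(1)$ on bounded sets, such that for $\gamma>2$ and every ball $D$ the variables $t^{3\gamma/4}e^{2t}\int_De^{\gamma(\tilde h_t-2t)}dx$ are tight as $t\to\infty$.
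\end{enumerate}

We use \ref{M3} only to determine the order of $a_N$ when $\gamma>2$.

\section{Classification of the limits}\label{S3}

We first treat speed measures of bounded mass, for which we also obtain a formula for the limit. The general case follows by truncation.

\subsection{Speed measures of bounded mass}

When $\mu_N$ has compact support, define the Green operator
\[
K_{N,\beta}f:=R^N_\beta(\rho_Nf).
\]
It is bounded, self-adjoint and nonnegative definite on $L^2(\mu_N)$. The resolvent identity for Feynman--Kac semigroups reads
\begin{equation}\label{e:res}
R^N_\beta f=(1+\la K_{N,\beta})R^{N,\la}_\beta f\qquad\text{for bounded }f.
\end{equation}

\begin{prop}\label{P:bdd}
Suppose that the $\mu_N$ are supported in one compact set and have bounded total mass. Then along a subsequence $\mu_N\cv\Pi$ for a finite depth measure $\Pi$. Along this subsequence, for rational $\la>0$ and continuous $f,g$,
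\begin{equation}\label{e:formula}
\lim_{\beta\to\infty}\limsup_{N\to\infty}\Big|\la\big\langle f,(1+\la K_{N,\beta})^{-1}g\big\rangle_{\mu_N}-\nu^\Pi_\la(fg)\Big|=0.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\mu_N$ converges weakly to a finite measure $\mu$.

\emph{Step 1: compactness of the semigroups.} The inequality $1-e^{-a}\le a$ and symmetry give, for bounded $f,g\ge0$,
\begin{equation}\label{e:duh}
0\le\int g\,(P^N_t-T^{N,\la}_t)f\,dx\le\la\int_0^t\mu_N\big(P^N_rg\cdot P^N_{t-r}f\big)\,dr.
\end{equation}
In particular $\|(P^N_t-T^{N,\la}_t)f\|_1\le C\la t\|f\|_\infty$ for all bounded $f$.

Fix $f\in C_c(\R^d)$ and $0<\e<t$, and put $f_N=T^{N,\la}_{t-\e}f$. Then $T^{N,\la}_tf$ is within $C\e$ of $P^N_\e f_N$ in $L^1$. By \ref{W2}, $P^N_\e f_N-P_\e f_N\to0$ pointwise and boundedly. The functions $P_\e f_N$ are bounded and equicontinuous. Hence $\{T^{N,\la}_tf\}_N$ is precompact in $L^2_{\rm loc}$. It is dominated by $P^N_t|f|$, which converges to $P_t|f|$ in $L^1$ by Scheff\'e's lemma, and so in $L^2$. It is therefore precompact in $L^2$.

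Moreover,
\[
\|T^{N,\la}_{r+t}f-T^{N,\la}_rf\|_2\le\|P^N_tf-f\|_2+C\sqrt t .
\]
The first term on the right is increasing in $t$ and converges to $\|P_tf-f\|_2$. This gives equicontinuity in time. Along a subsequence we thus have $T^{N,\la}_t\to T^\la_t$ strongly for all $t$ and all rational $\la>0$. The limit is a strongly continuous symmetric semigroup with $0\le T^\la_tf\le P_tf$ for $f\ge0$. Let $(\sE^\la,\sF^\la)$ be its Dirichlet form.

\emph{Step 2: identification for one $\la$.} The symmetric bilinear form
\[
\fb_t(f,g):=t^{-1}\langle g,(P_t-T^\la_t)f\rangle
\]
is represented by a positive Radon measure on $\R^d\times\R^d$. For $0\le w\in\sF^\la$ we have $\langle w,w-P_tw\rangle\le\langle w,w-T^\la_tw\rangle$, so $w\in H^1$. Taking positive and negative parts gives $\sF^\la\subset H^1$. On $\sF^\la$, the forms $\fb_t$ converge as $t\downarrow0$ to $\fb:=\sE^\la-\sE$.

For nonnegative $f,g\in C_c^\infty$, condition \ref{W1} gives $P^N_rg\to P_rg$ locally uniformly, and likewise for $f$. Passing to the limit in \eqref{e:duh}, we get
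\[
\limsup_{t\downarrow0}\fb_t(f,g)\le\la\mu(fg).
\]
Thus $C_c^\infty\subset\sF^\la$, and the measures representing $\fb_t$ converge vaguely to a measure carried by the diagonal. That is, $\fb(f,g)=\nu_\la(fg)$ on $C_c^\infty$ for a measure $\nu_\la\le\la\mu$.

Let $F$ be a compact polar set. Choose $f_j\in C_c^\infty$ with $\1_F\le f_j\le1$, with supports shrinking to $F$, and with $f_j\to0$ in $H^1$. Then $f_j\to\1_F$ in $L^2(\nu_\la)$, so $(f_j)$ is $\sE^\la$-Cauchy. Since $\sE^\la$ is closed and $f_j\to0$ in $L^2$, we get $\nu_\la(F)=0$. Hence $\nu_\la$ is smooth.

By the core property, $\sE^\la$ extends the Dirichlet form of $T^{\nu_\la}$. Conversely, let $0\le w\in\sF^\la$. Then $w\wedge j\in H^1\cap L^2(\nu_\la)$, and positivity of $\fb_t$ gives
\[
\nu_\la\big((w\wedge j)^2\big)=\fb(w\wedge j,w\wedge j)\le\fb(w,w).
\]
So $w\in L^2(\nu_\la)$. The two forms coincide, and $T^\la=T^{\nu_\la}$.

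\emph{Step 3: dependence on $\la$.} For $f,g\in C_c^\infty$, the identity \eqref{e:res} gives
\[
\beta^2\big\langle f,(R^N_\beta-R^{N,\la}_\beta)g\big\rangle
=\la\big\langle\beta R^N_\beta f,\,(1+\la K_{N,\beta})^{-1}\beta R^N_\beta g\big\rangle_{\mu_N}.
\]
Let $N\to\infty$ and then $\beta\to\infty$. The left side tends to $\sE^\la(f,g)-\sE(f,g)=\nu_\la(fg)$. The functions $\beta R^N_\beta f$ and $\beta R^N_\beta g$ tend locally uniformly to $f$ and $g$, and $(1+\la K_{N,\beta})^{-1}$ is a contraction on $L^2(\mu_N)$. This proves \eqref{e:formula} with $\nu_\la$ in place of $\nu^\Pi_\la$. It extends to continuous $f,g$ by uniform approximation.

Take $f=g=\sqrt\phi$ with $0\le\phi\in C_c(\R^d)$. By the spectral theorem, the first term in \eqref{e:formula} is the integral of $\la/(1+\la u)$ against a measure on $[0,\infty)$. That measure has mass $\mu_N(\phi)$ and does not depend on $\la$. The integrand vanishes at infinity, so a vague limit point $\varsigma_\phi$ of these measures satisfies
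\[
\nu_\la(\phi)=\int\frac\la{1+\la u}\,\varsigma_\phi(du)\quad\text{for all rational }\la>0,\qquad\varsigma_\phi([0,\infty))\le\mu(\phi).
\]
The first identity determines $\varsigma_\phi$. Hence $\phi\mapsto\varsigma_\phi$ is additive and positively homogeneous. The positive bilinear form $(\phi,\psi)\mapsto\varsigma_\phi(\psi)$ is therefore represented by a finite measure $\Pi$ on $\R^d\times[0,\infty)$, and $\nu_\la=\nu^\Pi_\la$. Lemma \ref{L:FK} completes the proof.
\end{proof}

\subsection{Tight clocks}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Uniqueness is part of Lemma \ref{L:FK}, and (T) is necessary because $S_t<\infty$. Now assume (T).

\emph{Truncation.} Let $\chi(x)=e^{-|x|}$ and $w_N:=R^{N,1}_1\chi$. Since
\[
R^{N,1}_1\rho_N(x)=\E_x\int_0^\infty e^{-t-A^N_t}\,dA^N_t\le1,
\]
symmetry gives $\mu_N(w_N)\le\int\chi\,dx$. Let $\mu^k_N$ be the restriction of $\mu_N$ to $\{w_N>1/k\}\cap B(0,k)$. Its mass is at most $Ck$.

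Let $\tau$ be the first time at which $w_N(W^N)\le1/k$. The strong Markov property at $\tau$ and the definition of $w_N$ give, for $a>0$,
\[
\P_p\Big(\tau\le t,\ A^N_{t+1}\le a,\ \sup_{r\le t+1}|W^N_r|\le a\Big)\le e^{1+2a}/k.
\]
By (T) and \ref{W1}, it follows that
\begin{equation}\label{e:trunc}
\lim_{k\to\infty}\limsup_{N\to\infty}\P_p(A^{N,k}_t\ne A^N_t)=0.
\end{equation}

By Proposition \ref{P:bdd}, we may pass to a subsequence along which $\mu^k_N\cv\Pi^k$ for every $k$. Write $\nu^k_\la=\nu^{\Pi^k}_\la$. The semigroups $T^{\nu^k_\la}$ decrease in $k$, so Step 2 above shows that the measures $\nu^k_\la$ increase. Let $\nu_\la$ and $A^\la$ be the increasing limits of $\nu^k_\la$ and of their PCAFs. The measures $\nu_\la$ charge no polar set and satisfy \eqref{e:comp}. By (T),
\begin{equation}\label{e:small}
\E_pe^{-A^\la_t}\ge\inf_N\E_pe^{-\la A^N_t}\longrightarrow1\qquad\text{as }\la\downarrow0.
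\end{equation}
Since $A^\la\ge\la A^1$ for $\la\le1$, we get $A^1_t<\infty$ $\P_p$-a.s.

\emph{Smoothness of $\nu_1$.} The functions $w^k:=R_1^{\nu^k_1}\chi$ decrease quasi-everywhere to
\[
w(x):=\E_x\int_0^\infty e^{-t-A^1_t}\chi(W_t)\,dt.
\]
As before $\nu^k_1(w^k)\le\int\chi\,dx$, and hence $\nu_1(w)<\infty$. Put $\mathcal Q_k(f)=\sE(f,f)+\|f\|_2^2+\nu_1^k(f^2)$. For $j\ge k$,
\[
\mathcal Q_k(w^j-w^k)=\mathcal Q_k(w^j)-2\langle\chi,w^j\rangle+\langle\chi,w^k\rangle\le\langle\chi,w^k-w^j\rangle,
\]
because $\mathcal Q_k(w^j)\le\mathcal Q_j(w^j)=\langle\chi,w^j\rangle$. So $w^k\to w$ in $H^1$, and $w$ is quasi-continuous.

From a point where $w=0$, the functional $A^1$ becomes infinite immediately. If $\{w=0\}$ were not polar, $W$ would hit a compact subset of it with positive $\P_p$-probability. This contradicts the finiteness of $A^1$. Thus $w>0$ quasi-everywhere, and $\nu_1$ is smooth.

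\emph{The depth measure.} The measures $w(x)(1+u)^{-1}\Pi^k(dx,du)$ have first marginals bounded by the finite measure $w\nu_1$. Let $\Theta$ be a weak limit point on $\R^d\times[0,\infty]$. Then
\[
w(x)\,\nu_\la(dx)=\int_{u\in[0,\infty]}\frac{\la(1+u)}{1+\la u}\,\Theta(dx,du),
\]
where the integrand equals $1$ at $u=\infty$. The smooth measure $w^{-1}\Theta(dx,\{\infty\})$ is bounded by every $\nu_\la$. By \eqref{e:small} its PCAF vanishes, so it is zero. Hence $\Pi:=w(x)^{-1}(1+u)\Theta$ is a depth measure with $\nu^\Pi_\la=\nu_\la$. Now \eqref{e:cases}, \eqref{e:trunc} and Lemma \ref{L:approx} give $\mu_N\cv\Pi$.

(ii) By Skorokhod's representation theorem, we may assume that $W^N\to W$ locally uniformly and that $A^N_t\to S_t$ for all rational $t$. The inverses of the $A^N$ then converge to the inverse of $S$ at each continuity point of the latter. If $S$ is strictly increasing, its inverse is continuous, and monotonicity makes the convergence locally uniform. Composing with $W^N$ proves both claims.
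\end{proof}

\section{Identification of the limit on the lattice}\label{S4}

From now on $d\ge2$ and $W^N$ is simple random walk. We give a criterion for $\mu_N\cv\Pi$ that involves only the measures $\mu_N$, and deduce Theorem \ref{T2}.

\subsection{An energy criterion}

Partition $\LL_N$ into cubes of $L^d$ sites, called \emph{blocks}. We take $L=1$ if $d\ge3$, and allow any $L=N^{o(1)}$ if $d=2$. The corners $x_Q$ of the blocks $Q$ form the lattice $(L/N)\Z^d$. Write $x\sim z$ if $x$ and $z$ lie in the same block. By Subsection \ref{S:green}, for fixed $\beta$,
\begin{equation}\label{e:flat}
G^N_\beta(x,z)=(1+o(1))g_N\qquad\text{uniformly over }x\sim z.
\end{equation}
For a measure $\mu$ on $\LL_N$, define
\[
[\mu]_N:=\sum_Q\big(\mu(Q)\wedge g_N^{-1}\big),\qquad
I_\delta(\mu):=\sum_{x\not\sim z,\ |x-z|<\delta}G^N_1(x,z)\mu(x)\mu(z).
\]
Let $\bar I_\delta(\mu)$ be the last sum without the restriction $x\not\sim z$.

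\begin{lemma}\label{L:negl}
If $A$ is the clock of $\mu$, then $\E_p[1\wedge A_t]\le2e^t\|p\|_\infty[\mu]_N$.
\end{lemma}

\begin{proof}
A block $Q$ contributes at most $t\|p\|_\infty\mu(Q)$ to $\E_pA_t$. By the strong Markov property and \eqref{e:flat}, the walk started at $x$ visits $Q$ before time $t$ with probability at most $2e^tG^N_1(x,x_Q)/g_N$. Under $\P_p$ this probability is thus at most $2e^t\|p\|_\infty/g_N$. Use the first bound when $\mu(Q)\le1/g_N$ and the second otherwise.
\end{proof}

The \emph{depth} of a block is $u_Q:=g_N\mu_N(Q)$. Set
\[
\Theta_N:=\sum_Q\frac{\mu_N(Q)}{1+u_Q}\,\delta_{(x_Q,u_Q)}.
\]
For random $\mu_N$ and $\Pi$, we say that $\mu_N\cv\Pi$ \emph{in law} if every subsequence has a further subsequence along which $\mu_N\cv\Pi$ almost surely in some coupling.

\begin{prop}\label{P:crit}
Let $\mu_N$ be random measures on $\LL_N$, and let $\Pi$ be a random measure on $\R^d\times[0,\infty)$ such that $\nu^\Pi_1$ is Radon. Assume the following.
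\begin{enumerate}[label=\rm(C.\arabic*)]
\item\label{C1} $\Theta_N\to(1+u)^{-1}\Pi$ in law, for the vague topology on $\R^d\times[0,\infty]$.
\item\label{C2} For every ball $D$ and every $\e>0$ there are random unions of blocks $U_N$ such that
\[
\limsup_N\bP\big([\mu_N|_{D\setminus U_N}]_N>\e\big)\le\e,\qquad
\lim_{\delta\downarrow0}\limsup_N\bE I_\delta(\mu_N|_{U_N})=0.
\]
\end{enumerate}
Then $\Pi$ is almost surely a depth measure, and $\mu_N\cv\Pi$ in law.
\end{prop}

\begin{proof}
\emph{Step 1: a deterministic case.} Suppose that the $\mu_N$ are deterministic and supported in one compact set, that $\sum_Q\mu_N(Q)\delta_{(x_Q,u_Q)}$ converges weakly to a finite measure $\Pi$, and that $\lim_\delta\limsup_NI_\delta(\mu_N)=0$.

Write $K=K_{N,\beta}$ with $\beta\ge1$, and let $K^0f(x):=g_N\sum_{z\sim x}f(z)\mu_N(z)$. Put
\[
v=(1+\la K)^{-1}1,\qquad v^0=(1+\la K^0)^{-1}1.
\]
By \eqref{e:res}, $v=\beta R^{N,\la}_\beta1$. Hence $0\le v\le1$ and $\la Kv\le1$. Together with \eqref{e:flat} this gives $\la K^0v\le2$.

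On a block $Q$, the operator $(1+\la K^0)^{-1}$ is the identity minus $\la u_Q/(1+\la u_Q)$ times the $\mu_N$-average over $Q$. So $v^0=1/(1+\la u_Q)$ on $Q$, and the norm of this operator on $L^1(\mu_N)$ is at most $2$. Since $(1+\la K^0)(v-v^0)=\la(K^0-K)v$, we obtain from \eqref{e:flat} that
\[
\|v-v^0\|_{L^1(\mu_N)}\le o(1)+2\la\sum_{x\not\sim z}G^N_\beta(x,z)\mu_N(x)\mu_N(z).
\]
Pairs with $|x-z|<\delta$ contribute at most $I_\delta(\mu_N)$ to the sum. The contribution of the other pairs vanishes as $N\to\infty$ and then $\beta\to\infty$. Therefore
\[
\lim_{\beta\to\infty}\limsup_N\|v-v^0\|_{L^1(\mu_N)}=0.
\]
Also $\la v^0\mu_N\to\nu^\Pi_\la$ weakly. By \eqref{e:formula} with $g=1$, every subsequential limit given by Proposition \ref{P:bdd} equals $\Pi$. Hence $\Pi$ is a depth measure and $\mu_N\cv\Pi$.

\emph{Step 2: the general case.} Let $U^k_N$ be given by \ref{C2} for $D_k=B(0,k)$ and $\e=2^{-k}$. Consider $\Theta_N$ together with the countably many variables
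\[
1\wedge[\mu_N|_{D_k\setminus U^k_N}]_N,\qquad 1\wedge I_{1/j}(\mu_N|_{U^k_N})\qquad(j,k\ge1).
\]
Along a subsequence they converge jointly in law, and in a suitable coupling they converge almost surely. By \ref{C2}, the Borel--Cantelli lemma and monotonicity in $j$, we have almost surely
\[
\lim_k\lim_N\,1\wedge[\mu_N|_{D_k\setminus U^k_N}]_N=0,\qquad
\lim_{\delta\downarrow0}\limsup_NI_\delta(\mu_N|_{U^k_N})=0\quad\text{for all }k.
\]

Fix such a realization. Choose $r_k$ so that $(1+u)^{-1}\Pi$ gives mass at most $1/k$ to $D_{k+1}\times[r_k,\infty)$. Let $\mu^k_N$ be the restriction of $\mu_N$ to the blocks in $U^k_N$ that meet $D_k$ and have depth at most $r_k$. Its mass is bounded in $N$. The weight of $Q$ in $\Theta_N$ is within a factor $2$ of $\mu_N(Q)\wedge g_N^{-1}$, so
\begin{equation}\label{e:rest}
\lim_k\limsup_N\big[(\mu_N-\mu^k_N)|_{D_k}\big]_N=0.
\end{equation}

Any subsequence has a further one along which $\sum_Q\mu^k_N(Q)\delta_{(x_Q,u_Q)}$ converges to some $\Pi^k\le\Pi$ for every $k$. Step 1 gives $\mu^k_N\cv\Pi^k$. By \eqref{e:rest}, $(\nu_\la^\Pi-\nu_\la^{\Pi^k})(D)\to0$ for each ball $D$. So $\nu_1^\Pi$ charges no polar set, and $\Pi^k\to\Pi$ by \eqref{e:cases}. Finally, Lemma \ref{L:negl}, \eqref{e:rest} and \ref{W1} verify the remaining hypothesis of Lemma \ref{L:approx}. Thus $\mu_N\cv\Pi$ for this realization.
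\end{proof}

\subsection{Construction of walks with a prescribed limit}

\begin{proof}[Proof of Theorem \ref{T2}]
First let $\Pi$ be finite and compactly supported in $\R^d\times(0,\infty)$, and assume that its first marginal $\mu$ has finite energy: $\iint G_1\,d\mu\,d\mu<\infty$. Sample a Poisson process $\{(x_i,u_i)\}$ with intensity $g_Nu^{-1}\Pi$. Put mass $u_i/g_N$ at the site $\hat x_i$ whose cell contains $x_i$, and let $\mu_N$ be the sum of these masses. By \eqref{e:G},
\[
\bE\sum_{i\ne j,\ |\hat x_i-\hat x_j|<\delta}G^N_1(\hat x_i,\hat x_j)\frac{u_iu_j}{g_N^2}
\le C\iint_{|x-z|<2\delta}G_1(x,z)\,\mu(dx)\mu(dz).
\]
The right side tends to zero with $\delta$, which gives \ref{C2} with $U_N=\LL_N$.

Each pair with $\hat x_i=\hat x_j$ contributes at least $c/g_N$ to the sum. So the expected number of such pairs is $o(g_N)$, and the law of large numbers gives \ref{C1}. By Proposition \ref{P:crit}, $\mu_N\cv\Pi$ in law. As $\Pi$ is deterministic and the convergence is metrizable, we can choose one realization for each $N$ so that $\mu_N\cv\Pi$.

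The set of limits attained in this way is closed, by a diagonal argument. For general $\Pi$, choose increasing compact sets $F_k$ whose union carries $\nu_1$ and on which $\nu_1$ has finite energy. Restrict $\Pi$ to $F_k\times[0,k]$ and take the image under $(x,u)\mapsto(x,u\vee\e)$. The resulting measure is of the kind just treated. By \eqref{e:cases} it tends to $\Pi$ as $\e\downarrow0$ and then $k\to\infty$. Lastly, adding $1/N$ to $\rho_N$ makes it positive and does not change the limit.
\end{proof}

\section{The walk in the Gaussian free field}\label{S5}

In this section $d=2$. The process $(\mathsf X^N_{a_Nt})_{t\ge0}$ is the time-changed walk with speed measure
\[
\mu_N(x)=2e^{\gamma h(x)}/a_N.
\]
We will apply Proposition \ref{P:crit}. Fix a ball $D$; constants may depend on $D$, $m$ and $\gamma$.

\subsection{Decomposition of the field and a barrier}

The next lemma uses the Chebyshev polynomial method of Bauerschmidt \cite{Ba}.

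\begin{lemma}\label{L:dec}
There is a centered Gaussian field $(h_t(x):0\le t\le n,\ x\in\LL_N)$, stationary in $x$ and with independent increments in $t$, such that $h_n$ has the law of $h$ and the following hold for constants $c_0\ge1$ and $C$.
\begin{enumerate}[label=\rm(D.\arabic*)]
\item\label{D1} Each $t\mapsto h_t(x)$ is a standard Brownian motion.
\item\label{D2} For $t\ge c_0$, the restrictions of $(h_{t'}-h_t)_{t'\ge t}$ to two sets at distance at least $c_0e^{-t}$ are independent.
\item\label{D3} $\bE(h_t(x)-h_t(z))^2\le Ce^{2t}|x-z|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf P$ be the transition matrix of discrete time simple random walk, and let $\vartheta=2N^2/(m+2N^2)$. The covariance matrix of $h$ is $\frac{\pi\vartheta}2(1-\vartheta\mathsf P)^{-1}$. Define polynomials $\varphi_j$ of degree less than $2^{j+1}$ by
\[
\varphi_j(\cos\theta)=\prod_{i=0}^{j-1}\cos^4(2^{i-1}\theta)=\Big(\frac{\sin(2^{j-1}\theta)}{2^j\sin(\theta/2)}\Big)^4,\qquad0\le\theta\le\pi,
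\]
and put $C_j=\frac{\pi\vartheta}2\varphi_j(\vartheta\mathsf P)(1-\vartheta\mathsf P)^{-1}$. We have $\varphi_0=1$, $\varphi_j(1)=1$ and $0\le\varphi_{j+1}\le\varphi_j$ on $[-1,1]$. So $C_j-C_{j+1}$ is nonnegative definite. It is also a polynomial in $\mathsf P$, and its entries vanish at distance $2^{j+2}/N$ or more.

At frequency $\zeta\in[-\pi,\pi]^2$ we have $\cos\theta=\vartheta(\cos\zeta_1+\cos\zeta_2)/2$. Thus $\theta\asymp|\zeta|+1/N$ and $1-\cos\theta=|\zeta|^2/4+O(|\zeta|^4+N^{-2})$. Also $\varphi_j\le C(2^j\theta)^{-4}$ and $1-\varphi_j\le C(2^j\theta)^2$. For $j\le j_*:=\lfloor\log_2N\rfloor$, Fourier inversion therefore gives
\[
t_j:=C_j(0,0)=\log(N2^{-j})+O(1),\qquad C_j(0,0)-C_j(0,x)\le C4^{-j}N^2|x|^2.
\]
Let $h_t$ have covariance rate $C_{j_*}/t_{j_*}$ on $[0,t_{j_*}]$, and rate $(C_j-C_{j+1})/(t_j-t_{j+1})$ on $[t_{j+1},t_j]$ for $j<j_*$. The three properties follow from the estimates above.
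\end{proof}

We take $h=h_n$ and let $\sG_t$ be the filtration of $(h_t)$. Put
\[
Y_t(x):=2t-h_t(x),\qquad\ee_t(x):=e^{2h_t(x)-2t}=e^{2t-2Y_t(x)}.
\]
Under the tilted law $\ee_t(x)\bP$, the process $(Y_r(x))_{r\le t}$ is a standard one-dimensional Brownian motion. We denote such a motion by $B$, with law $P$ and expectation $E$. By the reflection principle, its transition density when killed at $0$ satisfies, for $a,y>0$,
\begin{equation}\label{e:q}
q_t(a,y)\le\sqrt{2/\pi}\;ay\,t^{-3/2},\qquad\int_0^\infty q_t(a,y)\,dy\le\sqrt{2/\pi}\;a\,t^{-1/2}.
\end{equation}
Both bounds are asymptotic equalities when $a,y=o(\sqrt t)$.

Weighting by $R^{-1}(B_t+R)\1\{\min_{[0,t]}B\ge-R\}$ turns $B+R$ into a three-dimensional Bessel process $\mathcal R$ started at $R$. Almost surely $\mathcal R_t/t^{1/4}\to\infty$ and $\mathcal R_t/t\to0$.

For $R\ge1$, let $\Omega_R$ be the event that $Y_t(x)\ge-R$ for all $t\le n$ and all sites $x$ within distance $1$ of $D$.

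\begin{lemma}\label{L:bar}
$\lim_{R\to\infty}\limsup_N\bP(\Omega_R^c)=0$.
\end{lemma}

\begin{proof}
For an integer $0\le j<n$, take an $e^{-j}$-net of these sites with at most $Ce^{2j}$ points. For $x$ in the net, let
\[
O:=\sup\{Y_j(x)-Y_t(z):|z-x|\le e^{-j},\ j\le t\le(j+1)\wedge n\}.
\]
If the barrier is first crossed during $[j,j+1]$, then some $x$ in the net satisfies $\min_{[0,j]}Y(x)\ge-R$ and $Y_j(x)+R\le O$.

Under $\ee_j(x)\bP$, the Gaussian variables defining $O$ have bounded means, by \ref{D3}. Using \ref{D1} and \ref{D3}, Dudley's bound and Borell's inequality show that $O>y$ has probability at most $Ce^{-cy^2}$ under this law. Put $y_j=R/2+\frac18\log(j+1)$ and split according to whether $O\le y_j$. Since $\ee_j(x)^{-1}=e^{-2j+2Y_j(x)}$, the bound \eqref{e:q} shows that the first crossing occurs in $[j,j+1]$ with probability at most
\[
Ce^{-2R}\Big(e^{2y_j}Ry_j^2(j+1)^{-3/2}+e^{-cy_j^2}\Big).
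\]
The sum over $j$ is at most $CR^3e^{-R}$.
\end{proof}

\subsection{Level sets of the coarse field}

Put
\[
\ell:=n^{1/4},\qquad\Lambda:=(\log n)^2.
\]
We use a cut time $s$ and a block size $L$. When $\gamma\le2$ we take $s=n$ and $L=1$. When $\gamma>2$ we take $s=n-3\ell$ and $L=\lfloor e^{2\ell}\rfloor$. Let $\eta=L/N$ and $\Gamma=\eta\Z^2$. In both cases $\eta\le Ce^{-s}$. For a function $\xi=\xi_N\ge0$ on $\R$, define
\[
Z[\xi]:=\sum_{x\in\Gamma}\eta^2\,\ee_s(x)\,\xi(Y_s(x))\,\delta_x.
\]

\begin{lemma}\label{L:gmc}
We have $Z[\sqrt s]\to M_2$ vaguely in law. If $\gamma<2$, then $\mu_N\to M_\gamma$ vaguely in law. If $\gamma>2$, then $n^{3\gamma/4}\sum_{x\in D\cap\LL_N}e^{-\gamma Y_n(x)}$ is tight.
\end{lemma}

\begin{proof}
By \ref{D2}, the covariance of $h_s$ equals $\pi G^N_m$ at distances at least $c_0e^{-s}$. By \ref{D3}, it is $s+O(1)$ at smaller distances. So on bounded sets it is $-\log(|x-z|+e^{-s})+O(1)$, and it converges to $\pi G_m$ uniformly away from the diagonal.

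Extend $h_s|_\Gamma$ to $\R^2$ by a Lipschitz partition of unity. Do this so that the extension equals $h_s(x)$ on all but a fraction $1/n$ of $x+[0,\eta)^2$, and is elsewhere a convex combination of values at neighboring points. The covariance estimates persist. For the first two assertions, the exceptional region carries expected mass $O(\sqrt s/n)$ in each ball. They follow from \ref{M1} and \ref{M2}, by comparison with $h^\e$ for $\e=e^{-s}$.

For the last assertion, extend $h_n$ from $\LL_N$ in the same way. The sum is then bounded by a constant times the corresponding integral, and \ref{M2} and \ref{M3} apply.
\end{proof}

We call $\xi=\xi_N$ a \emph{profile with constant $c_\xi$} in either of two cases:
\begin{itemize}
\item $\xi\equiv\sqrt s$ and $c_\xi=1$;
\item $\xi\le n^C$, $\xi$ is supported in $[\Lambda^2/2,4\ell]$, and $s^{-3/2}\int y\,\xi(y)\,dy\to c_\xi<\infty$.
\end{itemize}

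\begin{prop}\label{P:level}
Let $\xi$ be a profile.
\begin{enumerate}[label=\rm(\roman*)]
\item For every $\e>0$ there are events $E_x\in\sG_s$ such that the restriction $\hat Z[\xi]$ of $Z[\xi]$ to $\{x\in D:E_x\text{ occurs}\}$ has bounded expected mass and satisfies
\[
\limsup_N\bP\big((Z[\xi]-\hat Z[\xi])(D)>\e\big)\le\e,\qquad\lim_{\delta\downarrow0}\limsup_N\bE\bar I_\delta(\hat Z[\xi])=0.
\]
\item For $f\in C_c(D)$, we have $Z[\xi](f)-c_\xi Z[\sqrt s](f)\to0$ in probability.
\end{enumerate}
If $\gamma<2$, assertion {\rm(i)} also holds with $\mu_N$ in place of $Z[\xi]$.
\end{prop}

\begin{proof}
Fix $R\ge1$ and $T\ge c_0$, and let
\begin{align*}
E'_x&:=\{Y_t(x)\ge-R\text{ on }[0,T],\ \ Y_t(x)\ge t^{1/4}\text{ on }[T,\ell],\ \ Y_\ell(x)\le\ell\},\\
E_x&:=E'_x\cap\{Y_t(x)\ge\Lambda\text{ on }[\ell,s]\}.
\end{align*}

\emph{First moments.} For $r\in\{-R,\Lambda\}$ and $a\ge r$, put
\[
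H^r(a):=\int_r^\infty q_{s-\ell}(a-r,y-r)\,\xi(y)\,dy.
\]
We have $\Lambda=o(\ell^{1/4})$ and $\ell=o(\sqrt s)$. So for both kinds of profile, \eqref{e:q} gives
\begin{equation}\label{e:H}
\begin{aligned}
H^{-R}(a)&\le C(a+R)&&\text{for all }a\ge-R,\\
H^r(a)&=\big(\sqrt{2/\pi}\,c_\xi+o(1)\big)a&&\text{uniformly for }a\in[\ell^{1/4},\ell].
\end{aligned}
\end{equation}
Tilt, and apply the Markov property at time $\ell$. Paths that violate $E'_x$ are handled by the first line of \eqref{e:H}. Paths in $E_x'\setminus E_x$ are handled by the second line, applied to $H^{-R}-H^\Lambda$. This gives
\[
\bE\big[(Z[\xi]-\hat Z[\xi])(D);\Omega_R\big]\le CR\,P(\mathcal R-R\text{ violates the conditions in }E'_x)+o(1).
\]
The right side vanishes as $N\to\infty$ and then $T\to\infty$. With Lemma \ref{L:bar}, this proves the first estimate in (i) for suitable $R$ and $T$.

In the same way, for $f\ge0$,
\begin{equation}\label{e:cond}
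\bE\big[\hat Z[\xi](f)\mid\sG_\ell\big]=\big(\sqrt{2/\pi}\,c_\xi+o(1)\big)\sum_{x\in\Gamma\cap D}\eta^2f(x)\,\ee_\ell(x)Y_\ell(x)\1_{E'_x}.
\end{equation}
The sum does not depend on $\xi$, and its mean is at most $CR$.

\emph{Second moments.} Constants may now depend on $R$. Let $w(x)=\ee_s(x)\xi(Y_s(x))\1_{E_x}$, so that $\bE w(x)\le C$. We claim that
\begin{equation}\label{e:one}
\bE[w(z)\mid\sG_t]\le Ce^{2t}t^{-3}\qquad\text{for }T\le t\le s.
\end{equation}
For $t\le\ell$, the left side is at most $C\ee_t(z)(Y_t(z)+R)\1\{Y_t(z)\ge t^{1/4}\}$, by \eqref{e:H} and optional stopping. For $t\ge\ell$, it is at most $n^C\ee_t(z)\1\{Y_t(z)\ge\Lambda\}$. Both bounds imply \eqref{e:one}, since $\ee_t=e^{2t-2Y_t}$.

For $x,z\in\Gamma$, let $t=s\wedge\log(c_0/|x-z|)$. If $t\ge T$, then $w(x)$ and $w(z)$ are conditionally independent given $\sG_t$, by \ref{D2}. Hence
\[
\bE[w(x)w(z)]\le Ce^{2t}t^{-3}.
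\]
For fixed $x$, at most $C\eta^{-2}e^{-2j}$ points $z$ have $t\in[j,j+1)$. Moreover $G^N_1(x,z)\le Ct$ by \eqref{e:G}. For small $\delta$ it follows that
\[
\bE\bar I_\delta(\hat Z[\xi])\le C\sum_{j\ge\log(1/\delta)-1}j^{-2}.
\]
This completes the proof of (i).

Only pairs with $t>\ell$ contribute to the conditional variance of $\hat Z[\xi](f)$ given $\sG_\ell$. So this variance has mean at most $C\sum_{j\ge\ell-1}j^{-3}\to0$. By \eqref{e:cond}, $\hat Z[\xi](f)-c_\xi\hat Z[\sqrt s](f)\to0$ in probability. Letting $T\to\infty$ and then $R\to\infty$ removes the truncation and proves (ii).

Finally let $\gamma<2$. Choose $\e'>0$ with $\gamma^2/2+\gamma\e'<2$, and use
\[
E_x=\{h_t(x)\le(\gamma+\e')t\text{ on }[T,n]\},\qquad w(x)=e^{\gamma h_n(x)-\gamma^2n/2}\1_{E_x}.
\]
The discarded mass has mean at most $CP(B_t>\e't\text{ for some }t\ge T)$, which is small for large $T$. Also $\bE[w(z)\mid\sG_t]\le e^{(\gamma^2/2+\gamma\e')t}$. So \eqref{e:one} holds, and the energy bound follows as above.
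\end{proof}

\subsection{The traps when $\gamma>2$}

In this subsection $\gamma>2$ and $\alpha:=2/\gamma$. Recall that $s=n-3\ell$ and $L=\lfloor e^{2\ell}\rfloor$. Read the fine field backwards by setting
\[
V_t(x):=Y_{n-t}(x)-Y_n(x),\qquad0\le t\le3\ell.
\]
These variables are independent of $\sG_s$, and
\begin{equation}\label{e:V}
\bE e^{2V_t(x)}=e^{-2t},\qquad\bP(V_t(x)\ge y)\le e^{-2t-2y}.
\end{equation}
Under $e^{2V_{3\ell}(x)+6\ell}\bP$, the process $V(x)$ is a standard Brownian motion.

A site $x$ is \emph{interior} if its distance to every other block is at least $c_0e^{\ell-n}$. All but a fraction $Ce^{-\ell}$ of the sites in a block are interior. A site is \emph{good} if it is interior, $V_t(x)\ge\Lambda^2$ on $[\ell,3\ell]$, and $V_{3\ell}(x)\le\ell$. Put
\[
\Sigma_Q:=\sum_{x\in Q\text{ good}}e^{\gamma V_{3\ell}(x)},\qquad J_Q:=\gamma^{-1}\log\Sigma_Q.
\]
If $\Sigma_Q>0$, then $\Lambda^2\le J_Q\le3\ell$. Expressions containing a factor $\Sigma_Q^\alpha$ are understood to vanish when $\Sigma_Q=0$. The law of $\Sigma_Q$ does not depend on $Q$. Define
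\begin{equation}\label{e:kappa}
\kappa_N:=\eta^{-2}e^{-2s}\,\bE[\Sigma_Q^\alpha J_Q].
\end{equation}

\begin{lemma}\label{L:kappa}
$c\le\kappa_N\le C\ell$.
\end{lemma}

\begin{proof}
Note that $\eta^2e^{2s}\asymp L^2e^{-6\ell}$. The upper bound follows from \eqref{e:V} and $\Sigma_Q^\alpha\le\sum_{x\in Q}e^{2V_{3\ell}(x)}$.

For the lower bound, let $\mathcal A$ be the set of paths $v$ with $v_t\ge t^{1/4}-1$ on $[0,3\ell]$ and $\e\sqrt\ell\le v_{3\ell}\le\ell$. The Bessel process started at $2$ stays above $1+t^{1/4}$ forever with positive probability, and $\mathcal R_{3\ell}/\sqrt\ell$ is tight in $(0,\infty)$. So for a small fixed $\e$,
\[
P(B\in\mathcal A)=E[2/\mathcal R_{3\ell};\ \mathcal R-2\in\mathcal A]\ge c\ell^{-1/2}.
\]

Let $\sN_j$ count the interior sites $x\in Q$ with $V(x)\in\mathcal A$ and $V_{3\ell}(x)\in[j,j+1)$. These sites are good. For $x,z\in Q$, put $t=(n-\log(c_0/|x-z|))_+\le3\ell$. By \ref{D2}, $V_t(z)$ is independent of the path $V(x)$. If $z$ is counted, then $V_t(z)\ge t^{1/4}-1$, which has probability at most $Ce^{-2t-2t^{1/4}}$. For fixed $x$, at most $Ce^{2i}$ sites $z$ have $t\in[i,i+1)$. Hence $\bE\sN_j^2\le C\bE\sN_j$, and so $\bP(\sN_j\ge1)\ge c\,\bE\sN_j$.

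A geometric sum is comparable with its largest term, so $\Sigma_Q^\alpha J_Q\ge c\sqrt\ell\sum_je^{2j}\1\{\sN_j\ge1\}$. Therefore
\[
\bE[\Sigma_Q^\alpha J_Q]\ge c\sqrt\ell\sum_je^{2j}\,\bE\sN_j\ge c\sqrt\ell\,L^2e^{-6\ell}P(B\in\mathcal A)\ge cL^2e^{-6\ell}.\qedhere
\]
\end{proof}

Let $\omega=\omega_N\to\infty$ with $\omega\le n^2$. This parameter is the order of the number of traps that we count. The choice relevant to the walk is $\omega=g_N$. Define $b=b_N$ by
\begin{equation}\label{e:b}
e^{2b}\kappa_N=\omega s^{3/2}.
\end{equation}
By Lemma \ref{L:kappa}, $|b|\le C\log n$. Put
\[
\tilde u_Q:=e^{\gamma(b-Y_s(x_Q))}\Sigma_Q.
\]
Call two distinct blocks \emph{close} if $|x_Q-x_{Q'}|\le2c_0e^{-s}$. If two distinct blocks are not close, then $\Sigma_Q$ and $\Sigma_{Q'}$ are independent, by \ref{D2}.

\begin{lemma}\label{L:close}
Fix $k\ge1$. Let $\sN$ be the number of pairs of close blocks $(Q,Q')$ with $x_Q\in D$, $\tilde u_Q\ge1/k$ and $\tilde u_{Q'}>0$. Then $\bE\sN\to0$.
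\end{lemma}

\begin{proof}
We have
\[
\1\{\tilde u_Q\ge1/k\}\le k^\alpha\sum_{x\in Q}e^{2(b-Y_s(x_Q)+V_{3\ell}(x))},
\]
and each term of the sum has mean $e^{2b-2n}$. Let $x\in Q$ and let $z$ be an interior site of a block close to $Q$. Then
\[
t:=3\ell\wedge\big(n-\log(c_0/|x-z|)\big)\in[\ell,3\ell].
\]
By \ref{D2}, $V_t(z)$ is independent of the term indexed by $x$. If $z$ is good, then $V_t(z)\ge\Lambda^2$. For fixed $x$, at most $Ce^{2i}$ of these sites $z$ have $t\in[i,i+1)$. Summing \eqref{e:V} over $z$ and then over $x$ gives $\bE\sN\le Ck^\alpha e^{2b}\ell e^{-2\Lambda^2}\to0$.
\end{proof}

The following law of large numbers is the main step in the case $\gamma>2$.

\begin{prop}\label{P:traps}
In law, for the vague topology on $\R^2\times[0,\infty]$,
\begin{equation}\label{e:LLN}
\frac1\omega\sum_Q\frac{\tilde u_Q}{1+\tilde u_Q}\,\delta_{(x_Q,\tilde u_Q)}\longrightarrow M_2(dx)\otimes\frac{u^{-\alpha}\,du}{\gamma(1+u)}.
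\end{equation}
If $\omega=g_N$, then any random measures $\tilde\mu_N$ on $\LL_N$ with $\tilde\mu_N(Q)=\tilde u_Q/g_N$ satisfy {\rm\ref{C1}} and {\rm\ref{C2}} with $\Pi=M_2\otimes\gamma^{-1}u^{-\alpha}du$.
\end{prop}

\begin{proof}
For a Borel function $F$ with $0\le F(u)\le C(u\wedge1)$, put
\[
\Xi_F:=\frac1\omega\sum_QF(\tilde u_Q)\,\delta_{x_Q},\qquad\hat F(v):=e^{2v}F(e^{-\gamma v}).
\]
Since $\gamma>2$, we have $\hat F(v)\le Ce^{-c|v|}$. Also
\[
e^{2y}F\big(e^{\gamma(b-y)}\Sigma_Q\big)=e^{2b}\,\Sigma_Q^\alpha\,\hat F(y-b-J_Q).
\]
With \eqref{e:kappa} and \eqref{e:b}, this gives the exact identity
\begin{equation}\label{e:xiF}
\bE[\Xi_F\mid\sG_s]=Z[\xi_F],\qquad
\xi_F(y):=s^{3/2}\,\frac{\bE[\Sigma_Q^\alpha\hat F(y-b-J_Q)]}{\bE[\Sigma_Q^\alpha J_Q]}.
\end{equation}

\emph{Very shallow and very deep blocks.} Let $F(u)=(u\wedge1)\1\{u\notin[1/k,k]\}$. Keep only the part of $\Omega_R$ that concerns $Y(x_Q)$ up to time $s$. By \eqref{e:q}, and because $|b|+R\le J_Q$ whenever $\Sigma_Q>0$,
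\[
\bE[\Xi_F(D);\Omega_R]\le CRs^{-3/2}\int|y+R|\,\xi_F(y)\,dy\le CR\int(2+|v|)\hat F(v)\,dv.
\]
The right side tends to zero as $k\to\infty$. By Lemma \ref{L:bar}, $\Xi_F(D)\to0$ in probability as $N\to\infty$ and then $k\to\infty$.

\emph{The remaining blocks.} Now let $F$ be bounded and supported in $[1/k,k]$. Since $\Lambda^2\le J_Q\le3\ell$ and $|b|\le C\log n$, the function $\xi_F$ is a profile. Its constant is
\[
c_F=\lim_N\frac{\bE\big[\Sigma_Q^\alpha\int(J_Q+b+v)\hat F(v)\,dv\big]}{\bE[\Sigma_Q^\alpha J_Q]}
=\int\hat F(v)\,dv=\frac1\gamma\int_0^\infty F(u)\,u^{-1-\alpha}\,du.
\]

Take the events $E_x$ of Proposition \ref{P:level}(i), and let $\hat\Xi_F$ be the restriction of $\Xi_F$ to $\{x\in D:E_x\text{ occurs}\}$. Given $\sG_s$, the mean of $\hat\Xi_F$ is $\hat Z[\xi_F]$, and the mean of $(\Xi_F-\hat\Xi_F)(D)$ is $(Z[\xi_F]-\hat Z[\xi_F])(D)$. So the discarded mass can be made arbitrarily small in probability. For $0\le f\in C_c(D)$, only equal or close blocks contribute to the conditional variance. Hence
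\[
\bE\operatorname{Var}\big(\hat\Xi_F(f)\mid\sG_s\big)\le C\omega^{-1}\bE\hat Z[\xi_F](D)+C\omega^{-2}\bE\sN\longrightarrow0.
\]
It follows that $\Xi_F(f)-Z[\xi_F](f)\to0$ in probability. By Proposition \ref{P:level}(ii),
\[
\Xi_F(f)-c_FZ[\sqrt s](f)\longrightarrow0\quad\text{in probability}.
\]
The measure $Z[\sqrt s]$ is the same for all $F$, and it converges in law to $M_2$. As $D$ is arbitrary, this and the estimate on shallow and deep blocks prove \eqref{e:LLN}. For $\omega=g_N$, this is \ref{C1}.

\emph{The energy condition.} Let $\omega=g_N$ and $F(u)=u\1_{[1/k,k]}(u)$. Let $U_N$ be the union of the blocks charged by $\hat\Xi_F$. For any ball $D'$ with closure in the interior of $D$, the estimates above make $[\tilde\mu_N|_{D'\setminus U_N}]_N$ small in probability, if we first choose $k$ and then the events $E_x$.

Close pairs of blocks contribute at most $Ck^2\sN/g_N$ to $I_\delta(\tilde\mu_N|_{U_N})$. For the other pairs, $G^N_1(x,z)\le CG^N_1(x_Q,x_{Q'})$ on $Q\times Q'$, and the two masses are conditionally independent given $\sG_s$. Hence
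\[
\bE I_\delta(\tilde\mu_N|_{U_N})\le C\,\bE\bar I_{2\delta}(\hat Z[\xi_F])+o(1).
\]
Now \ref{C2} follows from Proposition \ref{P:level}(i).
\end{proof}

\begin{lemma}\label{L:order}
$\kappa_N\asymp1$.
\end{lemma}

\begin{proof}
Only the upper bound remains. Suppose that $\kappa_N\to\infty$ along a subsequence. Apply \eqref{e:LLN} along it with $\omega=\kappa_N$, so that $e^{\gamma b}=s^{3\gamma/4}$. Since $M_2$ has full support, $\sum_{Q\subset D}\tilde u_Q\to\infty$ in probability.

By \ref{D3} and a union bound, with probability tending to one,
\begin{equation}\label{e:osc}
\max_{Q\cap D\ne\emptyset}\ \max_{x\in Q}|h_s(x)-h_s(x_Q)|\le C\sqrt n\,e^{-\ell}=o(1).
\end{equation}
On this event $\sum_{Q\subset D}\tilde u_Q\le2n^{3\gamma/4}\sum_{x\in D\cap\LL_N}e^{-\gamma Y_n(x)}$. The right side is tight by Lemma \ref{L:gmc}, a contradiction.
\end{proof}

It remains to show that the walk does not feel the sites that are not good.

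\begin{lemma}\label{L:bad}
Let $\omega=g_N$. Then, in probability,
\[
\frac1{g_N}\sum_{x\in D\text{ not good}}\big(1\wedge e^{\gamma(b-Y_n(x))}\big)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Each summand is at most $e^{2b-2n}\ee_n(x)e^{-c|Y_n(x)-b|}$, and $e^{2b}/g_N\le Cn^{3/2}$. Take expectations on $\Omega_R$ and tilt by $\ee_n(x)$. By Lemma \ref{L:bar}, it suffices to show that the average over $x\in D$ of
\[
E\Big[e^{-c|B_n-b|};\ \min_{[0,n]}B\ge-R,\ x\text{ is not good}\Big]
\]
is $o(n^{-3/2})$ for fixed $R$. Here goodness is defined using $V_t=B_{n-t}-B_n$.

The event $B_n>\Lambda^2/2$ contributes at most $e^{-c\Lambda^2}$. Sites that are not interior contribute at most $Ce^{-\ell}$, and the event $V_{3\ell}>\ell$ at most $e^{-\ell/6}$. All three are $o(n^{-3/2})$.

In the remaining case, $B+R$ stays nonnegative, visits $[0,2\Lambda^2]$ during $[s,n-\ell]$, and lies in $[0,2\Lambda^2]$ at time $n$. By \eqref{e:q}, the probability of surviving until such a visit is at most
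\[
Cn^{-3/2}\int_0^\infty y\,P\Big(y+\min_{[0,2\ell]}B\le2\Lambda^2\Big)dy\le Cn^{-3/2}\ell.
\]
After the first such visit, a time of at least $\ell$ remains. So by \eqref{e:q} the probability of surviving and ending in $[0,2\Lambda^2]$ is at most $C\Lambda^6\ell^{-3/2}$. The product is $Cn^{-3/2}\Lambda^6\ell^{-1/2}=o(n^{-3/2})$.
\end{proof}

\subsection{Convergence in the Skorokhod topology}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{The case $\gamma\le2$.} The blocks are single sites, and $\mu_N=Z[\sqrt n]$ if $\gamma=2$. By Lemma \ref{L:gmc}, $\mu_N\to M_\gamma$ in law. Proposition \ref{P:level}(i) gives \ref{C2}, with sets $U_N$ for which the full mass $\mu_N(D\setminus U_N)$ is small in probability. The diagonal terms of $\bar I_\delta$ show that
\[
\bE\sum_{x\in U_N}u_{\{x\}}\,\mu_N(x)\longrightarrow0.
\]
So all but a small part of the mass has depth tending to zero. This gives \ref{C1} with $\Pi=M_\gamma\otimes\delta_0$. By Proposition \ref{P:crit}, $\mu_N\cv\Pi$ in law, and $S^\Pi=A^{M_\gamma}$.

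\emph{The case $\gamma>2$.} Take $\omega=g_N$ in \eqref{e:b} and set $a_N=2g_Ne^{\gamma(2n-b)}$. Then
\[
\mu_N(x)=g_N^{-1}e^{\gamma(b-Y_n(x))}.
\]
By Lemma \ref{L:order}, $e^{2b}\asymp n^{5/2}$, so $a_N\asymp N^{2\gamma}(\log N)^{1-5\gamma/4}$.

Define $\tilde\mu_N(x)=g_N^{-1}e^{\gamma(b-Y_s(x_Q)+V_{3\ell}(x))}$ for good $x\in Q$, and $\tilde\mu_N(x)=0$ otherwise. By Propositions \ref{P:traps} and \ref{P:crit},
\[
\tilde\mu_N\cv\Pi:=M_2\otimes\gamma^{-1}u^{-\alpha}du\quad\text{in law}.
\]
By \eqref{e:osc}, the ratio $\mu_N/\tilde\mu_N$ tends to $1$ in probability, uniformly over the good sites of each ball. By Lemmas \ref{L:bad} and \ref{L:negl}, the other sites make a vanishing contribution to the clock. Hence $\mu_N\cv\Pi$ in law as well.

For this depth measure,
\[
\nu_\la=\frac1\gamma\int_0^\infty\frac{\la u^{-\alpha}}{1+\la u}\,du\cdot M_2=\frac{\pi}{\gamma\sin\pi\alpha}\,\la^\alpha M_2.
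\]
Multiplying $a_N$ by a constant, we may replace the prefactor by $1$. Then \eqref{e:S} says that $S_t=\sigma(A^{M_2}_t)$, with $\sigma$ as in the theorem. Thus $X^\Pi$ is Brownian motion time-changed first by $M_2$ and then by $\sigma^{-1}$.

\emph{Starting at the origin.} In all cases, work along a subsequence and in a coupling in which $\mu_N\cv\Pi$ almost surely. The PCAF of $M_{\gamma\wedge2}$ is finite from Lebesgue-a.e.\ starting point. By stationarity it is almost surely finite from the origin, so $S$ is defined under $\P_0$ and $S_{0+}=0$.

Fix $\delta>0$. By \ref{W2}, the law of $W^N_\delta$ under $\P_0$ converges in total variation to a Gaussian law. So the Markov property and $\mu_N\cv\Pi$ give the convergence under $\P_0$ of
\[
(W^N_{\delta+\cdot},\,A^N_{\delta+\cdot}-A^N_\delta)\quad\text{to}\quad(W_{\delta+\cdot},\,S_{\delta+\cdot}-S_\delta).
\]
By stationarity of $h$, for any density $p$ and any $\e>0$,
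\[
\limsup_N\bE\,\P_0(A^N_\delta>\e)=\limsup_N\bE\,\P_p(A^N_\delta>\e)\le\bE\,\P_p(S_\delta\ge\e),
\]
and the right side tends to zero with $\delta$. The displacement of $W^N$ during $[0,\delta]$ is also small, by \ref{W1}. Hence the law of $(W^N,(A^N_t)_{t\in\mathbb Q_+})$ under $\P_0$ converges in $\bP$-probability to that of $(W,(S_t)_{t\in\mathbb Q_+})$.

By \ref{M1}, $S$ is strictly increasing and unbounded in all three cases. The argument for Theorem \ref{T1}(ii) now shows that the law of $X^N$ under $\P_0$ converges in $\bP$-probability to that of $X^\Pi$. Every subsequence has a further subsequence with such a coupling, so the conditional laws converge in distribution along the full sequence.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} E. A\"id\'ekon and Z. Shi, The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014).

\bibitem{Ba} R. Bauerschmidt, A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157 (2013).

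\bibitem{BDM} J. Baxter, G. Dal Maso and U. Mosco, Stopping times and $\Gamma$-convergence. \emph{Trans. Amer. Math. Soc.} 303 (1987).

\bibitem{BCCR} G. Ben Arous, M. Cabezas, J. \v Cern\'y and R. Royfman, Randomly trapped random walks. \emph{Ann. Probab.} 43 (2015).

\bibitem{BC} G. Ben Arous and J. \v Cern\'y, Scaling limit for trap models on $\Z^d$. \emph{Ann. Probab.} 35 (2007).

\bibitem{Be15} N. Berestycki, Diffusion in planar Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).

\bibitem{Be17} N. Berestycki, An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{BL} M. Biskup and O. Louidor, Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).

\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016).

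\bibitem{CW} J. \v Cern\'y and T. Wassmer, Randomly trapped random walks on $\Z^d$. \emph{Stochastic Process. Appl.} 125 (2015).

\bibitem{CF} Z.-Q. Chen and M. Fukushima, \emph{Symmetric Markov Processes, Time Change, and Boundary Theory}. Princeton University Press, 2012.

\bibitem{CY} Z.-Q. Chen and Y. Yu, Discrete approximation to time-changed Brownian motions. arXiv:2609.07789.

\bibitem{CGL} A. Cortines, J. Gold and O. Louidor, Dynamical freezing in a spin glass system with logarithmic correlations. \emph{Electron. J. Probab.} 23 (2018).

\bibitem{CLMS} A. Cortines, O. Louidor, H. Ma and A. Svejda, Aging in a spin glass with logarithmic correlations. arXiv:2608.13361.

\bibitem{CHK} D. A. Croydon, B. M. Hambly and T. Kumagai, Time-changes of stochastic processes associated with resistance forms. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{DM} G. Dal Maso and U. Mosco, Wiener's criterion and $\Gamma$-convergence. \emph{Appl. Math. Optim.} 15 (1987).

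\bibitem{DGR} L. Desvillettes, F. Golse and V. Ricci, Derivation of a homogenized two-temperature model from the heat equation. arXiv:1305.6920.

\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330 (2014).

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed. De Gruyter, 2011.

\bibitem{GRV} C. Garban, R. Rhodes and V. Vargas, Liouville Brownian motion. \emph{Ann. Probab.} 44 (2016).

\bibitem{JS} J. Junnila and E. Saksman, Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} 22 (2017). Numbering as in arXiv:1506.05099.

\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29 (2019).

\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

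\bibitem{MRV} T. Madaule, R. Rhodes and V. Vargas, Glassy phase and freezing of log-correlated Gaussian potentials. \emph{Ann. Appl. Probab.} 26 (2016).

\bibitem{O} T. Ooi, Convergence of processes time-changed by Gaussian multiplicative chaos. arXiv:2305.00734.

\bibitem{RV} R. Rhodes and V. Vargas, Liouville Brownian motion at criticality. \emph{Potential Anal.} 43 (2015).

\bibitem{St} C. Stone, Limit theorems for random walks, birth and death processes, and diffusion processes. \emph{Illinois J. Math.} 7 (1963).

\end{thebibliography}

\end{document}
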